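# Every stably almost complex manifold of even dimension is log symplectic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin, Loizides, Sjamaar and Song showed that a log symplectic manifold whose normal crossing divisor has global defining functions is stably almost complex. We prove the converse for closed manifolds of every even dimension, with prescribed Chern classes and prescribed cohomology class. In particular, every closed orientable four-manifold is log symplectic. The proof rests on an approximation theorem for closed logarithmic forms of any degree. That theorem also gives a totally hyperbolic $\mathbb R^m$-action on every closed stably parallelizable $m$-manifold.

## 1. Introduction

Throughout, $M$ is a closed connected smooth manifold of dimension $m\ge2$. A *divisor* $\mathcal Z$ is a finite set of closed connected embedded hypersurfaces with normal crossings. The vector fields tangent to all of them are the sections of the log tangent bundle $T_{\mathcal Z}M$. A *log symplectic form* is a closed nondegenerate section of $\Lambda^2T^*_{\mathcal Z}M$. Its inverse is a Poisson structure whose Pfaffian vanishes to first order along each hypersurface.

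We call $\mathcal Z$ *defined* if every $Z\in\mathcal Z$ is the regular zero set of a function $f_Z\in C^\infty(M)$. This is automatic when $H^1(M;\mathbb Z/2)=0$. The *smooth part* of a closed log form is the $H^*(M;\mathbb R)$-component of its class in the Mazzeo–Melrose decomposition [11, §2.1].

For a defined divisor, Lin, Loizides, Sjamaar and Song [11, Theorem 2.8] prove that
$$T_{\mathcal Z}M\oplus\mathbb R\cong TM\oplus\mathbb R. \tag{1}$$
So a log symplectic manifold with defined divisor is stably almost complex. This underlies their quantization and their $[Q,R]=0$ theorem, recently extended to higher order poles in [9]. It leaves open which manifolds the theory applies to.

### Previous results

For divisors without crossings, every closed surface is log symplectic (Radko [14]), and there is an h-principle on open manifolds (Frejlich, Martínez Torres and Miranda [7]). Closed manifolds of dimension $2n\ge4$ are obstructed:

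- There must be a class $a\in H^2(M;\mathbb R)$ with $a^{n-1}\ne0$ (Mărcuț and Osorno Torres [12]).
- Cavalcanti [3] found a second obstruction, which helps to exclude $\#^k\mathbb{CP}^2$ for $k\geq 2$. He proved existence on simply connected four-manifolds after connected sum with $S^2\times S^2$.

With crossings, there are the toric examples of Gualtieri, Li, Pelayo and Ratiu [10], and an example on $S^4$ due to Miranda and Scott [13]. I know of no general existence theorem for closed manifolds of dimension at least four.

The closest result concerns folded symplectic forms, which degenerate along a hypersurface instead of having a pole, and do not define Poisson structures. Cannas da Silva [2] proved that these exist on an orientable even-dimensional manifold exactly when it is stably almost complex.

### New results

**Theorem A.** *A closed manifold $M^{2n}$ admits a log symplectic form with defined divisor if and only if it is stably almost complex.*

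*More precisely, let $E$ be a complex vector bundle of rank $n$ that is stably isomorphic to $TM$ as a real bundle, and let $a\in H^2(M;\mathbb R)$. Then there are a defined divisor $\mathcal Z$ and a log symplectic form $\omega$ with smooth part $a$ such that $T_{\mathcal Z}M$, with an $\omega$-compatible complex structure, is isomorphic to $E$. The hypersurfaces in $\mathcal Z$ can be taken of arbitrarily small diameter.*

**Corollary 1.1.**

1. *Every closed orientable four-manifold is log symplectic. So is every closed $\mathrm{Spin}^c$ six-manifold, every closed almost complex manifold and every even-dimensional homotopy sphere.*
2. *If $H^1(M^{2n};\mathbb Z/2)=0$, then $M$ is log symplectic for some divisor if and only if it is stably almost complex.*
3. *On a closed stably almost complex $M^{2n}$, every $\mathrm{Spin}^c$ structure is the one whose Dirac operator quantizes, in the sense of [11], some prequantized log symplectic form.*

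Theorem A follows from a statement about forms of any degree. For a defined divisor, call a log 1-form *elementary* if it equals
$$d\Big(h+\sum_Z c_Z\log|f_Z|\Big),\qquad h\in C^\infty(M),\ c_Z\in\mathbb R .$$

**Theorem B.** *Let $E$ be a Euclidean vector bundle of rank $m$ that is stably isomorphic to $TM$. Let $\alpha_1,\dots,\alpha_q$ be homogeneous sections of $\Lambda^{\geq 1} E^*$, and let $\varepsilon_0>0$. Then there are*

- *a defined divisor $\mathcal Z$ whose hypersurfaces have diameter less than $\varepsilon_0$,*
- *an isomorphism $\xi:T_{\mathcal Z}M\to E$, and*
- *closed log forms $\omega_j$, with $\deg\omega_j=\deg\alpha_j$,*

*such that $|(\xi^{-1})^*\omega_j-\alpha_j|<\varepsilon_0$ everywhere. Each $\omega_j$ is a polynomial with constant coefficients in elementary 1-forms.*

A second application concerns integrable systems. A faithful $\mathbb R^m$-action on $M^m$ is *totally hyperbolic* if near each point it is generated by
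$$x_1\partial_1,\dots,x_k\partial_k,\ \partial_{k+1},\dots,\partial_m$$
in suitable coordinates. Zung and Minh [16] classified these actions in terms of fans. Bouloc [1] constructed examples on $S^3$ and $\mathbb{RP}^3$. Such actions also appear as the targets of the tropical momentum maps of [10].

**Theorem C.** *$M$ admits a totally hyperbolic $\mathbb R^m$-action whose singular hypersurfaces form a defined divisor if and only if $M$ is stably parallelizable. In particular, every closed orientable three-manifold admits one.*

We do not treat divisors without defining functions, so Theorem A says nothing about non-orientable log symplectic manifolds.

### Method

We construct elementary forms $\theta_i$ with very small supports, and nearly parallel local sections $\bar v_i$ of $E$, such that $\sum\theta_i\otimes\bar v_i$ is a uniformly nondegenerate isomorphism $T_{\mathcal Z}M\to E$. Constant-coefficient polynomials in the $\theta_i$ are closed. Because the supports are small, they can approximate any form.

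As in [2], we first work on $M\times\mathbb R$ and then move $M$ inside it. The $\theta_i$ come from a logarithmic grid on a fan, pulled back by a rapidly oscillating section (§§3–5). The general position step is in the spirit of Thurston's jiggling [15]. In §6 we find a copy of $M$ transverse to the characteristic vector field. That step uses convexity of the fan, as in Edelsbrunner's acyclicity theorem [4].

## 2. Consequences of Theorem B

*Proof of Theorem A.* Necessity follows from (1). Conversely, a stable almost complex structure gives a bundle $E$ as in the statement, because a complex bundle of rank greater than $n$ over $M^{2n}$ splits off a trivial line.

Apply Theorem B to the fundamental 2-form $\alpha$ of a Hermitian metric on $E$. For small $\varepsilon_0$, the resulting form $\omega_0$ is nondegenerate and is homotopic to $\xi^*\alpha$ through nondegenerate forms.

Modulo exact log forms, $\omega_0$ is a linear combination of the forms $d\log|f_Z|\wedge d\log|f_{Z'}|$. These lie in the Mazzeo–Melrose summands $H^0(Z\cap Z')$, so $\omega_0$ has smooth part zero. Let $\omega_1$ be a smooth closed form representing $a$. For large $T$, the form $\omega=T\omega_0+\omega_1$ has all the required properties. ∎

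*Proof of Corollary 1.1.* The manifolds in (1) are stably almost complex; see [2] for dimensions four and six. Part (2) is immediate.

For (3), fix $\mathcal Z$, its defining functions and $\omega_0$, and take $a=c_1(L)$ for a line bundle $L$. Then $L$ is a prequantum bundle for $\omega$. The spinor module $\mathbb S$ of [11] does not depend on $L$, so $\mathbb S\otimes L$ runs through all $\mathrm{Spin}^c$ structures for one orientation. The divisor is nonempty, since otherwise $\omega_0$ would be an exact symplectic form. Changing the sign of one defining function gives the other orientation. ∎

*Proof of Theorem C.* The generators of such an action trivialize $T_{\mathcal Z}M$, so necessity follows from (1).

Conversely, apply Theorem B to the coordinate covectors of the trivial bundle. We obtain a log coframe $dH$, where $H:M\setminus\bigcup\mathcal Z\to\mathbb R^m$. The dual vector fields commute and generate an action. It is faithful because $H(w\cdot x)=H(x)+w$.

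Near a point where exactly $k$ hypersurfaces $\{f_j=0\}$ meet, $H$ equals $\sum_{j\le k} w_j\log|f_j|$ plus a smooth map. The $w_j$ are independent because $dH$ is a coframe. Extend them to a basis. In this basis the components of $H$ are $\log|x_j|$ for $j\le k$, where $x_j=f_je^{h_j}$ with $h_j$ smooth, and smooth functions $x_j$ for $j>k$. The $x_j$ are local coordinates in which the action has the required form. ∎

The rest of the paper proves Theorem B. We use five small parameters, chosen in the order
$$\vartheta\text{ and }\kappa,\qquad\text{then } r,\qquad\text{then }\varepsilon,\qquad\text{then }\delta .$$
The positive constants $C$ and $c$, and those implicit in $O(\cdot)$, are independent of all five. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $\delta\to0$ with the other parameters fixed.

## 3. A rapidly oscillating section

Put $V=E\oplus\mathbb R$ and $N=m+1$. Let $e$ be the unit section of the summand $\mathbb R$. Choose a metric connection on $E$, and extend it to $V$ with $\nabla e=0$. Since $N>\dim M$, the stable isomorphism gives $V\cong TM\oplus\mathbb R$.

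Embed $M$ in some $\mathbb R^Q$, with induced metric $g$. **In §§3 and 4, lengths on $M$ are measured in $g_\delta=\delta^{-2}g$.** A ball is written $\mathbb B(x,R)$. The *local expression* of a section of $V$ at $x$ is the $V_x$-valued map obtained from normal coordinates and radial parallel transport.

**Lemma 3.1.** *There are sections $\mu=\mu_\delta$ of $V$ and positive constants $b,B_0,B_1,\dots$ with the following property. On a ball of any fixed radius, for all small $\delta$, every local expression $f$ of $\mu$ satisfies*
$$|f|\ge1,\qquad |df(u)|\ge b|u|,\qquad |D^kf|\le B_k\quad(k\ge0). \tag{2}$$

*Proof.* We use Gromov's convex integration theorem [8, §2.4], [5, Theorem 18.4.1]: an open ample first-order differential relation that has a formal solution has a smooth solution. Ampleness refers to the affine spaces of 1-jets with prescribed value and prescribed restriction to a tangent hyperplane. It requires that, in each such space, every component of the relation have the whole space as its convex hull.

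Let $P=M\times(\mathbb R^Q/\mathbb Z^Q)$. Let $\mathcal D\subset TP$ have fibre $0\oplus T_xM\subset T_xM\oplus\mathbb R^Q$. For sections $\mu_0$ of the pullback of $V$ to $P$, consider the open relation "$\nabla\mu_0|_{\mathcal D}$ is injective". A monomorphism $TM\to V$ gives a formal solution.

If the hyperplane contains $\mathcal D$, the relation meets the affine space in everything or nothing. Otherwise the intersection is empty or is the complement of an affine subspace of codimension two. So the relation is ample, and a solution $\mu_0$ exists. Adding a constant multiple of $e$, we may assume $|\mu_0|\ge1$.

Put $\mu(x)=\mu_0(x,x/\delta)$. In rescaled normal coordinates $u$, the two arguments are $\exp^g_x(\delta u)$ and $\delta^{-1}\exp^g_x(\delta u)$. Their derivatives of each positive order are uniformly bounded. On a fixed ball, their first derivatives converge to $0$ and to the inclusion $T_xM\subset\mathbb R^Q$, respectively. Compactness of $P$ now gives (2). ∎

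Call a map from a closed Euclidean $m$-ball to Euclidean $N$-space *admissible* if it satisfies (2). On a fixed ball, the admissible maps form a $C^\infty$-compact set.

Write $\hat\mu=\mu/|\mu|$. The line bundle orthogonal to the image of $\nabla\mu$ is trivial, since $\det V\cong\det TM$. Let $\nu$ be a unit section of it. By (2), $|\nabla\nu|\le C$.

The next lemma says that $\mu$ cannot stay near one ray for long.

**Lemma 3.2.** *There are $R>2$ and $0<\eta<1/100$, depending only on $b,B_0,B_1,B_2$, with the following property. If $f$ is admissible, $v$ is a unit vector, and $\big|f/|f|-v\big|<10\eta$ along a path, then the endpoints of the path are at distance at most $R-1$.*

*Proof.* Take $l\in(0,1)$ small and put $\eta=l^2$. Along the path, $f$ is within $O(l^2)$ of the line $\mathbb Rv$. If $z$ and $z+u$ lie on the path and $|u|=l$, Taylor's formula gives
$$df_z(u)=hv+O(l^2),\qquad h=\langle f(z+u)-f(z),v\rangle .$$
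Hence $bl/2\le|h|\le2B_1l$ for small $l$.

Suppose that $u'$ is another such vector and that the corresponding $h'$ has the same sign as $h$. Then (2) gives $u/h-u'/h'=O(l)$. Both vectors have length at least $1/(2B_1)$, so normalizing them gives $|u-u'|=O(l^2)$. Thus $|u-u'|<l$ if $l$ is small.

Let $z_0$ be the initial point of the path. As long as the final point is farther than $l$ from $z_k$, let $z_{k+1}$ be the last point of the path at distance $l$ from $z_k$. Then $|z_{k+2}-z_k|\ge l$. Applying the previous paragraph at $z=z_{k+1}$, we see that $\langle f(z_k),v\rangle$ is monotone in $k$, with steps at least $bl/2$. There are therefore at most $4B_0/(bl)$ steps. Take $R=4B_0/b+3$. ∎

## 4. Fans

Choose a maximal 1-separated subset of $M$. At each of its points, choose an $\eta/2$-dense subset of the unit sphere of $V$, of fixed cardinality. Index all the resulting pairs as $(x_i,w_i)$, $i\in I$, and put $U_i=\mathbb B(x_i,2R)$. By volume comparison, each $U_i$ meets at most $C$ of the $U_j$.

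We will choose unit vectors $v_i(x_i)$ within $\eta/2$ of $w_i$ and extend them over $U_i$ by radial parallel transport. Then $\nabla v_i=O(\delta)$. For $J\subset I$, write $v_J$ for the wedge product of the $v_i$, $i\in J$, taken in a fixed order. Put $U_J=\bigcap_{i\in J}U_i$.

**Lemma 4.1.** *There is $\gamma\in(0,1)$ such that, for all small $\delta$, the $v_i$ can be chosen to satisfy the following on every $U_J$.*

- (G1) *If $|J|=N$, then $|v_J|\ge\gamma$.*
- (G2) *If $|J|=N-1$, then $|e\wedge v_J|\ge\gamma$.*
- (G3) *If $|J|=N+1$, then $|\det((v_i,1)_{i\in J})|\ge\gamma$.*
- (G4) *If $1\le|J|\le N$, then $|\mu\wedge v_J|+\max_{i\in J}|\langle\nu,v_i\rangle|\ge\gamma$.*

*Proof.* Let $f$ be admissible on the ball of radius $4R$, with unit normal $\nu_f$. For unit vectors $w=(w^1,\dots,w^k)$ with $1\le k\le N$, put
$$\mathfrak m(f,w)=\min_u\Big(|f(u)\wedge w^1\wedge\dots\wedge w^k|+\max_j|\langle\nu_f(u),w^j\rangle|\Big).$$

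Let the $w^j$ range over all vectors for a moment. The map $(u,s_1,\dots,s_k,w)\mapsto f(u)-\sum s_jw^j$ is a submersion at its zeros, because $f\ne0$ forces some $s_j\neq0$. By Sard's theorem, $f$ is transverse to the span of $w$ for almost every $w$. Hence $\mathfrak m(f,w)>0$ for almost every tuple of unit vectors.

The function $\mathfrak m$ is continuous on a compact space. It follows that the measure of $\{w:\mathfrak m(f,w)\le2\gamma\}$ tends to zero with $\gamma$, uniformly in $f$. The same holds for the quantities in (G1)–(G3), which are also positive almost everywhere.

Now choose the $v_i(x_i)$ independently and uniformly in their caps. For each nonempty $J$ with $|J|\le N+1$ and $U_J\ne\emptyset$, pick $x_J\in U_J$. Call $J$ *bad* if one of the relevant quantities is at most $2\gamma$, when computed for the vectors $v_i(x_J)$ and the local expression of $\mu$ at $x_J$.

The probability that $J$ is bad tends to zero with $\gamma$, uniformly in $J$ and $\delta$. This event is independent of the family of events indexed by sets disjoint from $J$. At most $\Delta$ of our sets meet $J$, where $\Delta\geq1$ does not depend on $\delta$. The Lovász local lemma [6] says that if all the probabilities are at most $1/(4\Delta)$, then some choice has no bad set. Fix such a $\gamma$ and such a choice.

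Finally, $U_J\subset\mathbb B(x_J,4R)$. In the radial trivialization at $x_J$, the $v_i$ with $i\in J$ are constant on $U_J$ up to $o(1)$, and $\nu=\pm\nu_f+o(1)$. This gives (G1)–(G4). ∎

Let
$$\Omega_i=\{x\in U_i:|\hat\mu(x)-v_i(x)|<10\eta\}.$$
Let $O_i$ be the union of the open ball $\mathbb B(x_i,1)$ and the components of $\Omega_i$ that meet it. By Lemma 3.2, and because the components of $\Omega_i$ are open,
$$O_i\subset\mathbb B(x_i,R),\qquad \partial O_i\cap\Omega_i=\emptyset. \tag{3}$$

Put $I(x)=\{i:x\in O_i\}$. The unit balls $\mathbb B(x_i,1)$ cover $M$, so the vectors $v_i(x)$, $i\in I(x)$, are $\eta$-dense in the unit sphere of $V_x$. Their convex hull contains $0$ in its interior, and it is simplicial by (G3).

Let $\Sigma_x$ be the set of facets of this polytope, regarded as $N$-element subsets $\sigma\subset I(x)$. The cones $C_\sigma=\sum_{i\in\sigma}\mathbb R_{\ge0}v_i$ form a complete fan. Let $(\ell^\sigma_i)_{i\in\sigma}$ be the basis dual to $(v_i)_{i\in\sigma}$, and set $\ell_i^\sigma=0$ for $i\notin\sigma$. Put
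$$\Phi_\sigma=\sum_i\ell_i^\sigma,\qquad L_\sigma=\Phi_\sigma(e).$$
These objects are defined on all of $U_\sigma$. By (G1) and (G2),
$$|\ell_i^\sigma|\le1/\gamma,\qquad |L_\sigma|\le N/\gamma,\qquad |\ell_i^\sigma(e)|\ge\gamma\quad(i\in\sigma). \tag{4}$$
An $N$-element set $\sigma\subset I(x)$ belongs to $\Sigma_x$ exactly when $\Phi_\sigma(v_j)<1$ for all $j\in I(x)\setminus\sigma$.

A *wall* is the common facet of two adjacent cones $C_\sigma$ and $C_{\sigma'}$. Let $\mathbf n_{\sigma\sigma'}$ be its unit normal pointing into $C_{\sigma'}$. Write $\sigma\to\sigma'$ if $\langle e,\mathbf n_{\sigma\sigma'}\rangle>0$. In that case
$$\langle e,\mathbf n_{\sigma\sigma'}\rangle\ge\gamma,\qquad L_{\sigma'}-L_\sigma\ge\gamma^2. \tag{5}$$
The first inequality follows from (G2). For the second, let $\sigma'\setminus\sigma=\{j\}$. Then
$$\Phi_{\sigma'}-\Phi_\sigma=(1-\Phi_\sigma(v_j))\,\ell_j^{\sigma'}.$$
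Here $1-\Phi_\sigma(v_j)\ge\gamma$ by (G3), and $\ell^{\sigma'}_j(e)\ge\gamma$ by (4).

The fan changes discontinuously with $x$, but only away from the direction of $\mu(x)$.

**Lemma 4.2.** *For each $x_0\in M$ there is a set $\mathcal S$ with the following property. For all $x$ near $x_0$, we have $\mathcal S\subset\Sigma_x$, and $\mathcal S$ includes every $\sigma\in\Sigma_x$ whose cone contains a unit vector within $\eta$ of $\hat\mu(x)$.*

*Proof.* For $\sigma\in\Sigma_x$, the unit vectors of $C_\sigma$ lie in the spherical cap $\{\Phi_\sigma\ge1\}$. The interior of this cap contains no $v_j$ with $j\in I(x)$, so the cap has diameter at most $2\eta$.

Let $\mathcal S$ consist of those $\sigma\in\Sigma_{x_0}$ whose vertices are all within $4\eta$ of $\hat\mu(x_0)$. For $x$ near $x_0$ we have $I(x)\supset I(x_0)$, and each additional index $j$ satisfies $x_0\in\partial O_j$. By (3), such a $v_j(x_0)$ is at least $10\eta$ away from $\hat\mu(x_0)$. So it lies outside the caps of all members of $\mathcal S$. Strict inequalities persist, and hence $\mathcal S\subset\Sigma_x$.

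Conversely, suppose that at points $x$ arbitrarily near $x_0$, a given $\sigma$ lies in $\Sigma_x$ and has a direction within $\eta$ of $\hat\mu(x)$. Its vertices at $x_0$ are then within $3\eta$ of $\hat\mu(x_0)$. So $\sigma\subset I(x_0)$ by (3). In the limit, $\Phi_\sigma(v_j)\le1$ at $x_0$ for all $j\in I(x_0)\setminus\sigma$, and the inequality is strict by (G3). Thus $\sigma\in\mathcal S$. There are only finitely many $\sigma$, so the lemma follows. ∎

## 5. A logarithmic grid on $M\times\mathbb R$

Set
$$K=(12N+1)/\gamma^2,\qquad S=6N+KN/\gamma+1,\qquad X=M\times[-S,S].$$
Give $M\times\mathbb R$ the metric $\varepsilon^{-2}g_\delta+ds^2$. Pull $V$ back to it, and define the section
$$p(x,s)=\varepsilon^{-1}\mu(x)+s\,\nu(x).$$
The derivative $\nabla p$ sends $\partial_s$ to $\nu$. On unit vectors tangent to $M$, it differs by $O(\varepsilon|s|)$ from the value of $\nabla\mu$ on the corresponding $g_\delta$-unit vectors. So on any fixed range of $s$, for small $\varepsilon$, the map $\nabla p$ and its inverse have norm at most $C$, with $C$ independent of the range.

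**We identify the tangent space at $(x,s)$ with $V_x$ by $\nabla p$.** Under this identification, $ds=\langle\nu,\cdot\rangle$.

Let $\rho$ be a smooth radial probability density on $\mathbb R^N$ that is positive exactly on the open unit ball. Put $\rho_r=r^{-N}\rho(\cdot/r)$, where $r<\gamma/8$. Let $T_i:V_x\to[0,\infty)$ be the continuous function equal to $\ell_i^\sigma$ on $C_\sigma$ for each $\sigma\in\Sigma_x$. At $(x,s)\in X$ define
$$t_i=(T_i*\rho_r)(p),\qquad \chi_\sigma=(1_{C_\sigma}*\rho_r)(p),$$
with $\chi_\sigma=0$ if $\sigma\notin\Sigma_x$. Then $\sum_\sigma\chi_\sigma=1$, and $t_i=0$ unless $x\in O_i$.

For small $\varepsilon$, the directions of all points within distance $1$ of $p$ are within $\eta$ of $\hat\mu$. By Lemma 4.2, each of $t_i$ and $\chi_\sigma$ is therefore locally a fixed sum of at most $C$ integrals over cones. Each integral is a smooth $O(N)$-invariant function of $p$ and the generators of the cone. In particular, $t_i$ and $\chi_\sigma$ are smooth on $X$.

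Write $\partial$ for differentiation in $p$ with the fan held fixed. The arguments of these integrals range over a compact set that does not depend on $\delta$, and $\nabla v_j=o(1)$. Hence
$$d\chi_\sigma=\partial\chi_\sigma+o(1),\qquad dt_i=a_i+o(1),\qquad\text{where } a_i:=\partial t_i=\sum_\sigma\chi_\sigma\ell_i^\sigma. \tag{6}$$
Note that $|a_i|\le1/\gamma$ and $\sum_i a_i\otimes v_i=\mathrm{id}$.

Let $\rho_{\sigma\sigma'}\ge0$ be the integral of $\rho_r(p-\cdot)$ over the wall between $C_\sigma$ and $C_{\sigma'}$. For any numbers $h_\sigma$, the divergence theorem gives
$$\sum_\sigma h_\sigma\,\partial\chi_\sigma=\sum_{\sigma\to\sigma'}(h_{\sigma'}-h_\sigma)\,\rho_{\sigma\sigma'}\,\langle\mathbf n_{\sigma\sigma'},\cdot\rangle. \tag{7}$$

Call $i$ *deep* at a point if $t_i\ge1/4$ there. Since $T_i$ is $1/\gamma$-Lipschitz, it differs from $t_i$ by less than $1/4$ on the closed $r$-ball about $p$. So if $i$ is deep, then $T_i>0$ on that ball, and every cone or wall meeting the ball has $v_i$ as a generator. Therefore
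$$a_j(v_i)=\delta_{ij},\qquad\partial\chi_\sigma(v_i)=0\qquad\text{for deep $i$ and all $j,\sigma$.} \tag{8}$$

Fix a smooth 2-periodic function $\lambda$ that equals $1$ on $[-\frac14,\frac14]$, and whose zeros are simple and form the set $\frac12+\mathbb Z$. Put $\lambda_i=\lambda(t_i)$. Then $\lambda_i=1$ unless $i$ is deep.

Our elementary forms will be the restrictions of $dt_i/\lambda_i$ to a hypersurface. To find that hypersurface, let $\mathrm{vol}$ be a local unit volume form of $V$, and define
$$\Theta=\sum_{|J|=m}\mathrm{vol}(e\wedge v_J)\Big(\prod_{i\notin J}\lambda_i\Big)\,dt_J,\qquad W=\sum_i\lambda_i\,a_i(e)\,v_i .$$
Here $dt_J$ is the wedge product of the $dt_i$, $i\in J$. We have $|W|\le C$, and $W-e$ is a linear combination of the $v_i$ with $i$ deep.

**Lemma 5.1.** $\Theta=\iota_W\mathrm{vol}+o(1)$.

*Proof.* By (6), it suffices to prove equality at a given point after replacing each $dt_i$ by $a_i$. Both sides are then polynomials in the numbers $\lambda_i$ with $i$ deep, so we may assume these are nonzero. Let
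$$A=\mathrm{id}-\sum_{i\text{ deep}}(1-\lambda_i)\,a_i\otimes v_i .$$
Then $Ae=W$. By (8), $\det A=\prod_i\lambda_i$ and $a_j\circ A=\lambda_ja_j$ for all $j$. Hence $A^{-1}=\sum_j\lambda_j^{-1}a_j\otimes v_j$. Expanding, the sum in question equals
$$(\det A)\,(A^{-1})^*(\iota_e\mathrm{vol})=\iota_{Ae}\mathrm{vol}.\qquad∎$$

## 6. A copy of $M$ transverse to $W$

Inside a single cone, $W$ is essentially a product of one-dimensional vector fields. We first construct a function that increases along this product field. We then join the functions for different cones, using (5).

### 6.1. Interpolation on a lattice

Fix a smooth even function $\beta$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[0,\frac14]$, vanishes on $[\frac34,\infty)$, and satisfies $\beta(t)+\beta(1-t)=1$ on $[0,1]$. For a function $\varphi:(\frac12+\mathbb Z)^N\to\{0,1\}$, put
$$\tilde\varphi(y)=\sum_k\varphi(k)\prod_i\beta(y_i-k_i).$$

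On a lattice cube, $\partial_i\tilde\varphi$ is a nonnegative combination of the differences $\varphi(k+\mathbf 1_i)-\varphi(k)$ along the edges of that cube in the $i$-th direction. It vanishes when $y_i$ is within $\frac14$ of a zero of $\lambda$.

Up to translation, only finitely many functions $\tilde\varphi$ occur on a closed lattice cube. By Sard's theorem and compactness, there are $c_0\in(0,1)$ and $\kappa_0>0$ such that, for every $\varphi$,
$$|\tilde\varphi-c_0|\le\kappa_0\quad\Longrightarrow\quad|d\tilde\varphi|\ge\kappa_0. \tag{9}$$

### 6.2. One cone

On $U_\sigma\times\mathbb R$ put
$$y^\sigma=(\ell_i^\sigma(p))_{i\in\sigma},\qquad F_\sigma=s+KL_\sigma .$$
On any fixed range of $s$, we have $dy_i^\sigma=\ell_i^\sigma+o(1)$ and $dF_\sigma=\langle\nu,\cdot\rangle+o(1)$. So $y^\sigma$ is a local diffeomorphism there, with $|(dy^\sigma)^{-1}|\le C$.

Let $z=(x,s)\in X$ with $\sigma\subset I(x)$. By (3), for small $\varepsilon$ the ball of any fixed radius about $z$ lies in $U_\sigma\times\mathbb R$. Lifting radial segments therefore gives a unique smooth right inverse $\psi$ of $y^\sigma$ on the cube $y^\sigma(z)+[-3,3]^\sigma$ that sends the centre to $z$. Its image is within distance $C$ of $z$. On this cube,
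$$\partial_i(F_\sigma\circ\psi)=\langle\nu(x),v_i(x)\rangle+O(\varepsilon)+o(1). \tag{10}$$
We take $\varepsilon$ and $\delta$ small enough that the error in (10) is less than $\gamma/4$.

Call a coordinate $k_i$ of a lattice point *attracting* if $\lambda'(k_i)\,\ell_i^\sigma(e)<0$, and *repelling* otherwise. The two types alternate. A *sink* is a lattice point all of whose coordinates are attracting. A sink $k^*$ is *adjacent* to $k$ if $|k_i^*-k_i|\le1$ for all $i$. Every lattice point has an adjacent sink.

For lattice points $k$ with $\max_i|k_i-y_i^\sigma(z)|\le1$, define
$$\varphi(k)=\begin{cases}1&\text{if }F_\sigma(\psi(k^*))>0\text{ for every sink $k^*$ adjacent to }k,\\0&\text{otherwise.}\end{cases}$$
Put $G_\sigma=\tilde\varphi\circ y^\sigma$ near $z$. The maps $\psi$ for nearby points $z$ agree on their common domain, and the signs of $\ell^\sigma_i(e)$ are locally constant. So $G_\sigma$ is a well-defined smooth function on the open set $\{\sigma\subset I(x)\}$ of $X$, with values in $[0,1]$.

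Writing $g_i^\sigma=(\partial_i\tilde\varphi)(y^\sigma)$, we have
$$dG_\sigma=\sum_{i\in\sigma}g_i^\sigma\ell_i^\sigma+o(1),\qquad|g_i^\sigma|\le C. \tag{11}$$

**Lemma 6.1.**

1. *$G_\sigma=1$ where $F_\sigma>6N$, and $G_\sigma=0$ where $F_\sigma<-6N$.*
2. *There is a constant $c_1>0$, independent of the five parameters, such that*
$$|G_\sigma-c_0|\le\kappa_0\quad\Longrightarrow\quad\sum_{i\in\sigma}g_i^\sigma\,\lambda(y_i^\sigma)\,\ell_i^\sigma(e)\ge c_1 .$$
3. *If $i\in\sigma$ and $|\langle\nu,v_i\rangle|\ge\gamma/2$, then $g_i^\sigma\langle\nu,v_i\rangle\ge0$.*

*Proof.* (1) By (10), $F_\sigma\circ\psi$ differs from $F_\sigma(z)$ by at most $6N$ on the cube.

(2) Consider a lattice edge in direction $i$. Every sink adjacent to its attracting end is also adjacent to its repelling end. So $\varphi$ is at least as large at the attracting end as at the repelling end. Along the edge, the vector field $\lambda(y_i)\ell_i^\sigma(e)\,\partial_i$ points toward the attracting end. Hence every summand is nonnegative.

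Where $g_i^\sigma\ne0$, we have $|\lambda(y_i^\sigma)|\ge c$. By (4), the $i$-th summand is therefore at least $c\gamma|g_i^\sigma|$. Now apply (9).

(3) Suppose $\langle\nu,v_i\rangle\ge\gamma/2$; the other case is symmetric. By (10), $F_\sigma\circ\psi$ increases in $y_i$. Consider an edge from $k$ to $k+\mathbf 1_i$ of a lattice cube containing $y^\sigma(z)$.

If $k_i$ is repelling, then $\varphi(k+\mathbf 1_i)\ge\varphi(k)$ as in (2). If $k_i$ is attracting, the sinks adjacent to $k+\mathbf 1_i$ are those adjacent to $k$ together with their translates by $2\cdot\mathbf 1_i$. Monotonicity then gives $\varphi(k+\mathbf 1_i)=\varphi(k)$. Hence $g_i^\sigma\ge0$. ∎

### 6.3. Joining the cones

For $0<\kappa<1$, define
$$H_\sigma=G_\sigma+\kappa F_\sigma,\qquad G=\sum_\sigma\chi_\sigma H_\sigma .$$
The function $G$ is smooth on $X$ by Lemma 4.2. By (4) we have $|F_\sigma|\le2S$, so $|H_\sigma|\le C$.

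If $\sigma\to\sigma'$, then $F_{\sigma'}-F_\sigma\ge12N+1$ by (5) and the choice of $K$. Lemma 6.1(1) then shows that $G_\sigma=0$ or $G_{\sigma'}=1$. In either case,
$$H_{\sigma'}-H_\sigma\ge\kappa. \tag{12}$$
By (6) and (11),
$$dG=\sum_\sigma H_\sigma\,\partial\chi_\sigma+\sum_\sigma\chi_\sigma\sum_{i\in\sigma}g_i^\sigma\ell_i^\sigma+\kappa\langle\nu,\cdot\rangle+o(1). \tag{13}$$

Let $Y=G^{-1}(c_0)$.

**Proposition 6.2.** *For small $\varepsilon$ and $\delta$, the set $Y$ is a regular level set in the interior of $X$. There is a diffeomorphism $\Psi:M\to Y$ such that $\Psi(x)$ is within distance $C$ of $(x,0)$.*

*Proof.* By Lemma 6.1(1) and the choice of $S$, we have $G>1$ where $s=S$, and $G<0$ where $s=-S$.

Fix a point of $X$ and a cone $C_\sigma$ containing $p$. Let $J=\{i\in\sigma:\ell_i^\sigma(p)\ge1\}$. For small $\varepsilon$ we have $|p|>N$, so $J$ is nonempty. Every $i\in J$ is deep.

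Since $\mu=\varepsilon p-\varepsilon s\nu$, we have
$$|\mu\wedge v_J|\le\varepsilon(N+S)\le\gamma/2.$$
By (G4), there are $i\in J$ and a choice of sign such that $w=\pm v_i$ satisfies $ds(w)=\langle\nu,w\rangle\ge\gamma/2$.

Evaluate (13) on $w$. The first term vanishes by (8). The second is nonnegative by Lemma 6.1(3), since $i$ belongs to every $\sigma'$ with $\chi_{\sigma'}\ne0$. Hence
$$dG(w)\ge\kappa\gamma/2-o(1)>0.$$

A partition of unity now gives a vector field $\zeta$ on $X$ with
$$|\zeta|\le C,\qquad ds(\zeta)>\gamma/4,\qquad dG(\zeta)>0.$$
Each trajectory runs from $s=-S$ to $s=S$ and has length at most $C$. It crosses each of $M\times\{0\}$ and $Y$ exactly once, transversely. Following trajectories defines $\Psi$. ∎

**Proposition 6.3.** *The parameters $\vartheta,\kappa,r$ can be chosen so that $dG(W)\ge c_1/4$ on $Y$, for small $\varepsilon$ and $\delta$.*

*Proof.* Write (13), evaluated on $W$, as
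$$dG(W)=\mathrm{Wall}+\mathrm{Bulk}+o(1),$$
where $\mathrm{Wall}=\sum_\sigma H_\sigma\,\partial\chi_\sigma(W)$ and $\mathrm{Bulk}$ is the sum of the other two terms. Then $|\mathrm{Bulk}|\le C$.

By (8), we may replace $W$ by $e$ in the wall term. Then (7), (5) and (12) give
$$\mathrm{Wall}\ge\kappa\gamma\sum_{\sigma\to\sigma'}\rho_{\sigma\sigma'}\ge0. \tag{14}$$

*Case 1: $\chi_\sigma\ge1-\vartheta$ for some $\sigma$.* Then $|G-G_\sigma|\le C(\vartheta+\kappa)$. For small $\vartheta$ and $\kappa$, the hypothesis of Lemma 6.1(2) therefore holds at our point of $Y$.

Moreover, $a_j=\ell_j^\sigma+O(\vartheta)$ for all $j$. Since $C_\sigma$ meets the $r$-ball about $p$, we also have $t_i=y_i^\sigma+O(r)$ for $i\in\sigma$. It follows that
$$\ell_i^\sigma(W)=\lambda(y_i^\sigma)\,\ell_i^\sigma(e)+O(\vartheta+r)\qquad(i\in\sigma).$$
Thus $\mathrm{Bulk}\ge c_1-C(\vartheta+\kappa+r)$. Fix $\vartheta$ and $\kappa$ so that this is at least $c_1/2$ for all small $r$. Together with (14), this settles Case 1.

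*Case 2: $\chi_\sigma<1-\vartheta$ for all $\sigma$.* Choose $\vartheta'\in(0,\frac12)$ such that the ball of radius $1-2\vartheta'$ has $\rho$-mass greater than $1-\vartheta$. The ball of radius $(1-2\vartheta')r$ about $p$ cannot lie in a single cone. So it contains a point $q$ of some wall.

Let $v_i$, $i\in J$, be the generators of that wall. The wall contains the parallelepiped
$$q+\sum_{i\in J}[0,\vartheta'r/N]\,v_i .$$
This lies within distance $(1-\vartheta')r$ of $p$. By (G2), its $(N-1)$-dimensional volume is at least $\gamma(\vartheta'r/N)^{N-1}$.

The corresponding $\rho_{\sigma\sigma'}$ is therefore at least $c(\vartheta)/r$, where $c(\vartheta)>0$ does not depend on $r$, $\varepsilon$ or $\delta$. By (14),
$$\mathrm{Wall}+\mathrm{Bulk}\ge\kappa\gamma\,c(\vartheta)/r-C.$$
This is at least $c_1/2$ for small $r$. ∎

## 7. Proof of Theorem B

Fix $\vartheta,\kappa,r,\varepsilon$ as above. In this section, "bounded" means bounded independently of $\delta$.

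By Lemma 5.1 and Proposition 6.3,
$$dG\wedge\Theta=(dG(W)+o(1))\,\mathrm{vol}$$
is bounded away from zero along $Y$. Since $dG$ is bounded, we conclude that
$$\Theta|_{TY}\ \text{ is bounded away from zero.} \tag{15}$$

**The divisor.** At a point of $Y$, let $J_0=\{i:\lambda_i=0\}$. Only sets $J\supset J_0$ contribute to $\Theta$ there. So (15) implies that the $dt_i|_{TY}$, $i\in J_0$, are linearly independent. The connected components of the sets $Y\cap\{\lambda_i=0\}$, $i\in I$, therefore form a normal crossing divisor $\mathcal Z$ on $Y$.

Each component projects into some $O_i$. By (3) and Proposition 6.2, its preimage under $\Psi$ lies in a ball of $g$-radius $O(\delta)$. By the Jordan–Brouwer theorem, it bounds a compact region in that ball, and so it has a global defining function. Thus $\mathcal Z$ is defined, and its hypersurfaces are arbitrarily small.

**The elementary forms.** Put
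$$\theta_i=\frac{dt_i}{\lambda(t_i)}\Big|_Y .$$
On the bounded range of $t_i$, the function $1/\lambda(t)$ is a smooth function plus finitely many terms $1/(\lambda'(k)(t-k))$. Also, $\log|t_i-k|$ differs by a smooth function from the sum of $\log|f_Z|$ over the components $Z$ of $Y\cap\{t_i=k\}$. Hence $\theta_i$ is elementary. Its support lies over $U_i$.

**The isomorphism.** Let $\bar v_i$ be the $E$-component of $v_i$, and define
$$\xi=\sum_i\theta_i\otimes\bar v_i:\ T_{\mathcal Z}Y\longrightarrow E|_Y .$$
Let $\xi^1,\dots,\xi^m$ be its components in a local orthonormal frame. Then
$$\xi^1\wedge\dots\wedge\xi^m=\pm\,\frac{\Theta|_{TY}}{\prod_i\lambda_i}.$$
By (15), this is a local generator of $\Lambda^mT^*_{\mathcal Z}Y$. So $\xi$ is an isomorphism.

Now replace one factor $\xi^j$ in this wedge product by $\theta_i$, and multiply by $\prod_k\lambda_k$. The result is a sum of boundedly many terms $\big(\prod_{k\notin J}\lambda_k\big)dt_J$ with bounded coefficients, so it is bounded. Cramer's rule and (15) give
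$$|\theta_i\circ\xi^{-1}|\ \text{ is bounded, uniformly in } i. \tag{16}$$

**The closed forms.** Let $\alpha$ be one of the given forms, of degree $k$. For each $J$ with $|J|=k$ and $U_J\neq\emptyset$, let $c_J$ be the value of the function $\alpha(\bar v_J)$ at some point of $U_J$. In the metric $g_\delta$, both $\nabla\alpha$ and $\nabla\bar v_i$ are $O(\delta)$, and $U_J$ is convex of diameter at most $4R$. Hence
$$\alpha(\bar v_J)=c_J+O(\delta)\quad\text{on }U_J .$$
Define
$$\omega=\sum_{|J|=k}c_J\,\theta_J,$$
where $\theta_J$ is the wedge product of the $\theta_i$, $i\in J$. This is a constant-coefficient polynomial in elementary forms, so it is closed. On the other hand,
$$\xi^*\alpha=\sum_{|J|=k}\alpha(\bar v_J)\,\theta_J .$$
At each point only boundedly many terms are nonzero. So (16) gives $(\xi^{-1})^*\omega-\alpha=o(1)$.

**Return to $M$.** Pull back $\mathcal Z$, $\xi$ and the forms $\omega$ by $\Psi$. The projection of $\Psi(x)$ to $M$ is at $g$-distance $O(\delta)$ from $x$. Parallel transport along the short geodesic between these points identifies $\Psi^*(E|_Y)$ isometrically with $E$, and it changes $\alpha$ by $o(1)$. Taking $\delta$ small proves Theorem B. ∎
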